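\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{A Gaussian Scale Mixture Proof That the Fr\"ohlich Polaron Has a Finite Critical Momentum at Every Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Motivation:
The Fr\"ohlich Hamiltonian describes an electron moving through a polar crystal. Its lowest energy $E(P)$ at total momentum $P$ cannot exceed the one-phonon threshold $E(0)+1$. In one and two dimensions the threshold is never reached (Spohn, 1988). In three dimensions it has long been expected to be reached at a finite momentum, beyond which the polaron no longer exists as a stable particle. To our knowledge this has been proved only for weak coupling.

\medskip\noindent Results:
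We prove it for every coupling constant $\alpha>0$. There is a critical momentum $P_c\le C(1+\alpha)^8$ such that a ground state exists if and only if $|P|<P_c$, and $E(P)=E(0)+1$ for all $|P|\ge P_c$. At large momentum the vacuum expectation of the semigroup has exact order $T^{-3/2}e^{-(E(0)+1)T}$. The proof treats the interaction as a product of kernels over overlapping groups and writes it as a Gaussian scale mixture, as Greenlaw et al.\ (2016) do for a bi-level shrinkage prior. Used in turn, the two full conditional distributions of the mixture reduce the problem to a geometric series over chains of phonons.
\end{abstract}

\section{Introduction}

An electron in a polar crystal deforms the lattice around it, and the electron together with this cloud of phonons is called a polaron (Fr\"ohlich, 1954). The total momentum $P$ is conserved, and the basic object of study is the lowest energy $E(P)$ available at momentum $P$. A polaron at rest together with one distant phonon can carry any momentum at energy $E(0)+1$, so the curve $E(P)$ has a ceiling. The question considered here is whether the curve reaches it.

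The expectation that it does in three dimensions comes from perturbation theory (Whitfield and Puff, 1965; Levinson and Rashba, 1973) and is supported by diagrammatic Monte Carlo (Prokof'ev and Svistunov, 1998). Spohn (1988) shows that in one and two dimensions the curve stays strictly below the ceiling, and leaves the three-dimensional case open; see also M{\o}ller (2006). Dahlb{\ae}k (2017) settles that case for sufficiently small coupling. For general coupling, Polzer (2023) shows that $E$ is nondecreasing and concave in $|P|^2$, so that the momenta with $E(P)<E(0)+1$ form either a ball or the whole space. For strong coupling, Mitrouskas et al.\ (2023) and Brooks and Seiringer (2024) identify the limiting curve as a truncated parabola. Their estimates have an additive error, and so cannot separate a curve that reaches the ceiling from one that only approaches it. We know of no proof that excludes the second possibility outside weak coupling.

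Let $\mathcal F$ be the bosonic Fock space over $L^2(\R^3)$, with vacuum $\Omega$, number operator $N$ and field momentum $P_f$. For $\alpha>0$ and $P\in\R^3$ the Hamiltonian takes the form
\begin{equation}\label{ham}
H(P)=\tfrac12|P-P_f|^2+N-\int_{\R^3}v(k)(a_k+a_k^*)\,dk,\qquad v(k)^2=\frac{\alpha}{2\pi^2|k|^2}.
\end{equation}
We write $E(P)=\inf\operatorname{spec}H(P)$, $E_0=E(0)$ and $E_*=E_0+1$. A ground state is an eigenvector with eigenvalue $E(P)$. Let $\mu_P$ be the spectral measure of $H(P)$ in the vector $\Omega$, and put
\[
Z_T(P)=\ip{\Omega}{e^{-TH(P)}\Omega},\qquad z(P)=\mu_P(\{E(P)\}).
\]
The number $z(P)$ is the quasi-particle weight. Constants $c,C$ are positive, and universal unless they carry subscripts.

\medskip
\noindent THEOREM. (Finite critical momentum) \emph{For every $\alpha>0$ there is a finite $P_c=P_c(\alpha)$ with the following properties.
\begin{enumerate}
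\item[(a)] If $|P|<P_c$, then $E(P)<E_*$ and $E(P)$ is an isolated eigenvalue of $H(P)$. If $|P|\ge P_c$, then $E(P)=E_*$ and $H(P)$ has no ground state.
\item[(b)] $c(1+\alpha)^2\le P_c\le C(1+\alpha)^8$.
\item[(c)] $z(P)\le C_\alpha\,(E_*-E(P))^{1/2}$ for all $P$.
\item[(d)] There is $P_*\le C(1+\alpha)^8$ such that, for $|P|\ge P_*$ and $T\ge2$,
\[
c_{\alpha,P}\,T^{-3/2}\le e^{E_*T}Z_T(P)\le 19\,T^{-3/2}.
\]
\end{enumerate}}

Our approach is motivated by the hierarchical model of Greenlaw et al.\ (2016), which builds on Park and Casella (2008) and Kyung et al.\ (2010). In that model the prior is a product of kernels attached to overlapping groups of coefficients, and each kernel receives its own latent scale. Given the scales, the coefficients are Gaussian and the precisions of overlapping groups add. The scales are dependent through a determinant factor, but they become independent once the coefficients are given. The polaron has the same structure, with time intervals as the groups. For the polaron this representation is due to Mukherjee and Varadhan (2020). It has been used by Betz and Polzer (2023) and Sellke (2024) to study the effective mass, and by Polzer (2023) for the results quoted above.

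The new step is a covering inequality that uses both conditionals. Given the scales, the momentum enters only through a penalized least squares problem, whose minimizer singles out a chain of intervals that carry large momentum. Given the path, the remaining scales form a Poisson process. They can therefore be integrated out at a cost confined to the times that the chain leaves uncovered. No exponential factor is lost on the covered times, and this is what allows us to reach the exact threshold. The chains have the shape of the laces of Brydges and Spencer (1985).

Section 2 sets up the scale mixture and proves the covering inequality. Section 3 sums over chains and tracks how the bounds scale with $\alpha$. Section 4 applies these estimates to prove the Theorem, and Section 5 describes what remains open. Some standard derivations are collected in the supplementary material.

\section{Methods}

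We rely on three published results.
\begin{enumerate}
\item[(K1)] The expression (\ref{ham}) defines a closed form on the form domain of $|P_f|^2+N$. The operators obtained by restricting $v$ to $|k|\le\Lambda$ are bounded below uniformly in $\Lambda$ and converge to $H(P)$ in the norm resolvent sense. Moreover $E(P)\ge-C(1+\alpha)^2$ (Lieb and Yamazaki, 1958; M{\o}ller, 2006; Griesemer and W\"unsch, 2016).
\item[(K2)] The essential spectrum of $H(P)$ begins at $E_*$ for every $P$ (Spohn, 1988; M{\o}ller, 2006). Thus $E(P)\le E_*$, and $E(P)$ is an isolated eigenvalue when $E(P)<E_*$.
\item[(K3)] There is a constant $m>0$ such that, for each fixed $x\in\R^3$, $E(\alpha^2x)-E_0\to\min\{|x|^2/(2m),1\}$ as $\alpha\to\infty$ (Mitrouskas et al., 2023; Brooks and Seiringer, 2024).
\end{enumerate}
Result (K3) serves only to obtain the exponents $2$ and $8$ in the Theorem. Without it the proof gives $\sqrt2\le P_c\le P_*\le C(1+\alpha)^{23}$.

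Let $f:[0,T]\to\R^3$ be a step function taking the values $q_1,\dots,q_r$ on consecutive segments of lengths $\ell_1,\dots,\ell_r$. Define
\[
Z_T[f]=\ip{\Omega}{e^{-\ell_1H(q_1)}\cdots e^{-\ell_rH(q_r)}\Omega},
\]
so that the constant function $P$ gives $Z_T(P)$. The Dyson expansion of this quantity is
\begin{equation}\label{dyson}
Z_T[f]=\sum_{n\ge0}\frac1{n!}\int\exp\Big\{-\frac12\int_0^T\Big|f-\sum_{i=1}^nk_i\one_{I_i}\Big|^2d\tau\Big\}\prod_{i=1}^nv(k_i)^2e^{-|I_i|}\,dk_i\,ds_i\,dt_i,
\end{equation}
where $I_i=[s_i,t_i]$, $0<s_i<t_i<T$ and $k_i\in\R^3$. In particular $Z_T[f]\ge0$. Positivity of the expansion also gives
\begin{equation}\label{pf}
E(P)=\inf\operatorname{supp}\mu_P,\qquad z(P)>0\iff H(P)\text{ has a ground state}.
\end{equation}
Both (\ref{dyson}) and (\ref{pf}) are standard (see Miyao, 2010, for the positivity), and they are derived in the supplementary material.

Formula (\ref{dyson}) can be read as the marginal likelihood for a regression of $f$ on the indicators of overlapping intervals, with prior $v(k)^2$ on each coefficient. This prior is a Gaussian scale mixture. If $\gamma_u$ denotes the $N(0,u^2I_3)$ density and $c_\alpha=\alpha\sqrt{2/\pi}$, then for $K\ge0$
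\begin{equation}\label{mix}
c_\alpha\int_0^\infty e^{-K^2/(2u^2)}\gamma_u(k)\,du=\frac{\alpha}{2\pi^2(|k|^2+K^2)},
\end{equation}
and $K=0$ gives $v(k)^2$.

We call $\xi=(s,t,u)$, with $0<s<t<T$ and $u>0$, a \emph{marked interval}. Let $X$ be a standard Brownian motion in $\R^3$, with law $W$ and expectation $\Ex$, and set
\[
\nu(d\xi)=c_\alpha e^{-(t-s)}\,ds\,dt\,du,\qquad \varphi_\xi(X)=e^{-u^2|X_t-X_s|^2/2},\qquad S_T=\int\varphi_\xi(X)\,\nu(d\xi).
\]
The hierarchical model is the following measure on pairs consisting of a path $X$ and a finite set $\Xi=\{\xi_1,\dots,\xi_n\}$ of marked intervals:
\begin{equation}\label{joint}
M_T(dX,d\Xi)=W(dX)\sum_{n\ge0}\frac1{n!}\prod_{i=1}^n\varphi_{\xi_i}(X)\,\nu(d\xi_i).
\end{equation}
Given $\Xi$, the path is Gaussian, and each $\xi_i$ adds $u_i^2$ to the precision along the increment $X_{t_i}-X_{s_i}$. The next proposition is known (Mukherjee and Varadhan, 2020; Betz and Polzer, 2023), and we include its short proof.

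\medskip
\noindent PROPOSITION 1. (Scale mixture representation) \emph{The measure $M_T$ is finite, and the following hold.
\begin{enumerate}
\item[(i)] $Z_T[f]=\Ex[\exp(i\int_0^Tf\cdot dX)\,e^{S_T}]$.
\item[(ii)] The $X$-marginal of $M_T$ is $e^{S_T}dW$. Given $X$, the set $\Xi$ is a Poisson process with intensity $\varphi_\xi(X)\nu(d\xi)$.
\item[(iii)] $Z_T(P)=\int e^{-|P|^2\sigma^2(\Xi)/2}\,dM_T$, where for $p\ge0$
\begin{equation}\label{mode}
p^2\sigma^2(\Xi)=\min_{y\in\R^n}\Big\{\int_0^T\Big(p-\sum_{i=1}^ny_i\one_{I_i}\Big)^2d\tau+\sum_{i=1}^n\frac{y_i^2}{u_i^2}\Big\}.
\end{equation}
\end{enumerate}}

{\bf Proof:} Since $\varphi_\xi(X)=\int e^{-ik\cdot(X_t-X_s)}\gamma_u(k)\,dk$, we have
\begin{equation}\label{gauss}
\Ex\Big[e^{i\int f\cdot dX}\prod_{i=1}^n\varphi_{\xi_i}\Big]=\int\exp\Big\{-\frac12\int_0^T\Big|f-\sum_ik_i\one_{I_i}\Big|^2d\tau\Big\}\prod_i\gamma_{u_i}(k_i)\,dk_i.
\end{equation}
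Integrate against $\nu^{\otimes n}/n!$ and sum over $n$. By (\ref{mix}) the right-hand side becomes (\ref{dyson}). The case $f=0$ shows that $M_T$ has total mass $\Ex e^{S_T}=Z_T(0)<\infty$, and dominated convergence then gives (i). Statement (ii) can be read off from (\ref{joint}).

For (iii), take $f\equiv P$ in (\ref{gauss}). The integrand is Gaussian in $(k_i)$, and its quadratic part does not involve $P$. Completing the square in each of the three coordinates shows that the integral equals its value at $P=0$ times $e^{-|P|^2\sigma^2/2}$. The value at $P=0$ is $\Ex\prod_i\varphi_{\xi_i}$, which is the density of the $\Xi$-marginal of $M_T$. \hfill$\square$

\medskip
The density just mentioned equals $\det(\delta_{ij}+u_iu_j|I_i\cap I_j|)^{-3/2}$, and it is the source of the dependence among the scales. We will never need to estimate it.

By (iii) and H\"older's inequality, $Z_T(P)$ is a nonincreasing and log-convex function of $|P|^2$. Taking $y=0$ in (\ref{mode}) gives $\sigma^2\le T$. By (\ref{pf}), $E(P)=-\lim_{T}T^{-1}\log Z_T(P)$. We thus recover the facts, due to Polzer (2023), that
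\begin{equation}\label{concave}
E(P)\text{ is a nondecreasing concave function of }|P|^2\in[0,\infty),
\end{equation}
together with the bounds
\begin{equation}\label{free}
Z_T(P)\ge e^{-|P|^2T/2}Z_T(0),\qquad E(P)\le E_0+|P|^2/2.
\end{equation}

A \emph{chain} is a sequence of intervals $I_i=[s_i,t_i]\subset(0,T)$, $i=1,\dots,n$, such that
\[
s_1<\dots<s_n,\qquad t_1<\dots<t_n,\qquad t_i<s_{i+2}\quad(i\le n-2).
\]
Consecutive intervals may overlap, but no time is covered three times. Let $\mathcal C_n(T)$ be the set of chains with $n$ intervals, with the empty chain allowed, and let $U=[0,T]\setminus\bigcup_iI_i$ be the uncovered set. For a parameter $K\ge1$, to be chosen later, define
\begin{equation}\label{g}
g(k)=\frac{\sqrt e\,\alpha}{2\pi^2(|k|^2+K^2)}.
\end{equation}

\medskip
\noindent PROPOSITION 2. (Covering inequality) \emph{If $K\ge1$ and $|P|\ge5(1+\alpha)K^2$, then for all $T>0$
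\begin{equation}\label{cover}
Z_T(P)\le\sum_{n\ge0}\int_{\mathcal C_n(T)}e^{-2|U|-\sum_i|I_i|}\int_{\R^{3n}}Z_T\Big[\sum_{i=1}^nk_i\one_{I_i}\Big]\prod_{i=1}^ng(k_i)\,dk_i\;ds\,dt.
\end{equation}}

{\bf Proof:} We first condition on the scales. Put $p=|P|$, fix a configuration $\Xi$ whose endpoints are distinct, and let $y$ attain the minimum in (\ref{mode}). Call $\xi_i$ \emph{active} if $u_i>K$ or $|y_i|>K$. With
\[
w(u)=\sqrt e\,e^{-K^2/(2u^2)},
\]
every active $\xi_i$ satisfies $e^{-y_i^2/(2u_i^2)}\le w(u_i)$. Indeed $w(u_i)\ge1$ in the first case, and the inequality is immediate in the second.

Among the families of active intervals whose union is the union of all the active intervals, choose one, $\Gamma$, that is minimal under inclusion. No member of $\Gamma$ contains another, so the left and right endpoints come in the same order. If $s_{i+2}\le t_i$ in that order, then $I_{i+1}\subset I_i\cup I_{i+2}$, contrary to minimality. Hence $\Gamma$ is a chain. Write $U_\Gamma$ for its uncovered set.

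Every interval of $\Xi$ that contains a time $\tau\in U_\Gamma$ is inactive. The residual $r(\tau)=p-\sum_iy_i\one_{I_i}(\tau)$ therefore satisfies $r(\tau)\ge p-Kn(\tau)$, where $n(\tau)$ counts the members of $\Xi\setminus\Gamma$ that contain $\tau$ and have $u\le K$. The inequality $r^2/2\ge\theta r-\theta^2/2$ with $\theta=1/(2K)$ gives
\[
\frac{r(\tau)^2}{2}\ge\beta-\frac{n(\tau)}2\quad(\tau\in U_\Gamma),\qquad\beta=\frac p{2K}-\frac1{8K^2}.
\]
In (\ref{mode}) we keep only the integral over $U_\Gamma$ and the penalties of the members of $\Gamma$. We then remove the dependence of $\Gamma$ on $y$ by summing over all chains contained in $\Xi$:
\begin{equation}\label{pointwise}
e^{-p^2\sigma^2(\Xi)/2}\le\sum_{\Gamma\subset\Xi}e^{-\beta|U_\Gamma|}\prod_{\xi\in\Gamma}w(u)\;\exp\Big\{\frac12\sum_{\xi\in\Xi\setminus\Gamma,\;u\le K}|[s,t]\cap U_\Gamma|\Big\}.
\end{equation}

We next condition on the path, so that $\Xi$ is Poisson with intensity $\varphi_\xi\nu$. By the multivariate Mecke formula (Last and Penrose, 2018, Chapter 4), the conditional expectation of the sum over $\Gamma$ is an integral over chains against $\prod_i\varphi_{\xi_i}\nu(d\xi_i)$, in which $\Xi\setminus\Gamma$ is replaced by a fresh copy of $\Xi$. For a fixed uncovered set $U$, the exponential formula for Poisson processes and the bound $\varphi_\xi\le1$ show that the last factor in (\ref{pointwise}) has expectation at most
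\[
\exp\Big\{c_\alpha K\iint_{s<t}\big(e^{|[s,t]\cap U|/2}-1\big)e^{-(t-s)}\,ds\,dt\Big\}.
\]
Since $e^x-1\le xe^x$, the double integral is at most
\[
\frac12\iint_{s<t}|[s,t]\cap U|\,e^{-(t-s)/2}\,ds\,dt\le\frac{|U|}2\int_0^\infty\ell e^{-\ell/2}\,d\ell=2|U|.
\]
The expectation is thus at most $e^{2\alpha K|U|}$, whatever the path. The assumption on $p$ gives $\beta-2\alpha K\ge\frac52-\frac18\ge2$. Integrating over $X$ and using Proposition 1(ii) and (iii), we obtain
\[
Z_T(P)\le\sum_{n\ge0}\int_{\mathcal C_n(T)}e^{-2|U|-\sum_i|I_i|}\int_{(0,\infty)^n}\Ex\Big[e^{S_T}\prod_i\varphi_{\xi_i}\Big]\prod_ic_\alpha w(u_i)\,du_i\;ds\,dt.
\]
By Proposition 1(i), the expectation equals $\int Z_T[\sum_ik_i\one_{I_i}]\prod_i\gamma_{u_i}(k_i)\,dk_i$. All terms are nonnegative, so we may integrate over the $u_i$ first. By (\ref{mix}), $c_\alpha\int w(u)\gamma_u(k)\,du=g(k)$, and (\ref{cover}) follows. \hfill$\square$

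\medskip
The right-hand side of (\ref{cover}) no longer involves $P$. Every time is charged at rate at least $1$, and at rate $2$ unless exactly one interval covers it. The full interaction is retained inside $Z_T[\,\cdot\,]$, so the energy $E_0$ is not perturbed.

\section{Summation over Chains and Scaling}

Let $G(q)=(H(q)-E_0+1)^{-1}$. By (\ref{concave}) we have $0\le G(q)\le1$. For a function $h\ge0$ on $\R^3$, define
\[
B(h)=\sup_{q\in\R^3}\;\sup_{\|\psi\|=1}\int h(k)\,\ip{\psi}{G(q+k)\psi}\,g(k)\,dk.
\]
This quantity is monotone and subadditive in $h$. We will use two bounds for it. It follows from (K1), as shown in the supplementary material, that there is a number $b$ with $1\le b\le C(1+\alpha)^2$ such that
\begin{equation}\label{resolvent}
G(q)\le\Big(\frac12+\frac{|q-P_f|^2}{8b}\Big)^{-1}\qquad\text{for all }q.
\end{equation}
The right-hand side is a multiplication operator. By the Hardy--Littlewood rearrangement inequality, $\int(|k|^2+K^2)^{-1}|k-x|^{-2}dk$ is largest at $x=0$, where it equals $2\pi^2/K$. This gives the first bound below, and $G\le1$ gives the second:
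\begin{equation}\label{B}
B(1)\le\frac{8\sqrt e\,\alpha b}{K}\le\frac{14\alpha b}{K},\qquad B(h)\le\frac{\sqrt e\,\alpha}{2\pi^2K^2}\int h(k)\,dk.
\end{equation}

\medskip
\noindent PROPOSITION 3. (Weight of a chain) \emph{Let $D\subset\R^3$ be bounded and measurable, and let $h_1,\dots,h_n$ be bounded and positive on $D$. Suppose that $0\le A_i(k)\le h_i(k)G(k)$, and that $J_0$ and $J_n$ are contractions. For $1\le i<n$, suppose that $J_i(k,k')$ either is a contraction that does not depend on $(k,k')$, or satisfies $0\le J_i(k,k')\le G(k+k')$. All operator families are assumed strongly measurable. Then
\[
\Big|\int_{D^n}\ip{\Omega}{J_0A_1(k_1)J_1(k_1,k_2)A_2(k_2)\cdots A_n(k_n)J_n\Omega}\prod_ig(k_i)\,dk_i\Big|\le\prod_{i=1}^nB(h_i).
\]}

{\bf Proof:} Write $B_i=B(h_i)$ and $\mathcal K=L^2(D,g\,dk;\mathcal F)$. Define $V_i:\mathcal F\to\mathcal K$ by $(V_i\psi)(k)=A_i(k)^{1/2}\psi$, so that $\|V_i\|^2\le B_i$. Let $Y_i$ be the operator on $\mathcal K$ with kernel $A_i(k)^{1/2}J_i(k,k')A_{i+1}(k')^{1/2}$. The integral in the statement equals
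\[
\ip{V_1J_0^*\Omega}{Y_1\cdots Y_{n-1}V_nJ_n\Omega}_{\mathcal K},
\]
so it suffices to prove that $\|Y_i\|\le(B_iB_{i+1})^{1/2}$.

If $J_i$ is constant, then $Y_i=V_iJ_iV_{i+1}^*$ and the bound is clear. Otherwise take $\Psi,\Phi\in\mathcal K$. Since $\|A_i(k)\|\le h_i(k)$, we can write
\[
A_i(k)^{1/2}\Psi(k)=h_i(k)^{1/2}x(k),\qquad A_{i+1}(k')^{1/2}\Phi(k')=h_{i+1}(k')^{1/2}x'(k'),
\]
with $\|x\|_{\mathcal K}\le\|\Psi\|_{\mathcal K}$ and $\|x'\|_{\mathcal K}\le\|\Phi\|_{\mathcal K}$. We apply the Cauchy--Schwarz inequality for the positive operator $J_i(k,k')$, and attach each scalar weight to the opposite vector. This bounds the integrand of $\ip{\Psi}{Y_i\Phi}$ in absolute value by
\[
\Big[h_{i+1}(k')\ip{x(k)}{G(k+k')x(k)}\Big]^{1/2}\Big[h_i(k)\ip{x'(k')}{G(k+k')x'(k')}\Big]^{1/2}.
\]
Against $g(k)g(k')\,dk\,dk'$, the first bracket has integral at most $B_{i+1}\|x\|_{\mathcal K}^2$ and the second at most $B_i\|x'\|_{\mathcal K}^2$. A second application of Cauchy--Schwarz completes the proof. \hfill$\square$

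\medskip
\noindent PROPOSITION 4. (Laplace transform bound) \emph{Let $0<\lambda\le1$, and suppose that $a(k)=E(k)-E_0+1-\lambda$ is positive for $k\ne0$. Put $h=1+1/a$ and $h_\varepsilon=h\varepsilon/(a+\varepsilon)$ for $\varepsilon>0$. If $K\ge1$, $B(h)\le1/4$ and $|P|\ge5(1+\alpha)K^2$, then
\begin{align}
\int_0^\infty e^{(E_0+\lambda)T}Z_T(P)\,dT&\le\frac32,\label{lap1}\\
\int_0^\infty(1-e^{-\varepsilon T})\,e^{(E_0+\lambda)T}Z_T(P)\,dT&\le\frac52\,\varepsilon+4B(h_\varepsilon).\label{lap2}
\end{align}
In particular $E(P)\ge E_0+\lambda$.}

\medskip
{\bf Proof:} Multiply (\ref{cover}) by $e^{(E_0+\lambda)T}$ and integrate over $T$. The endpoints of a chain with $n\ge1$ intervals divide $[0,T]$ into $2n+1$ segments. The first and last are uncovered. The others alternate between a segment covered by $I_i$ alone and a junction between $I_i$ and $I_{i+1}$, which is either a gap or an overlap. For each of the $2^{n-1}$ choices of junction types, the segment lengths range freely over $(0,\infty)^{2n+1}$, and the change of variables from $(s,t,T)$ has unit Jacobian.

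A segment of length $\ell$ contributes a factor $e^{-\ell L}$ to the product of operators, where
\[
L=\begin{cases}
H(0)-E_0+2-\lambda&\text{if it is uncovered},\\
H(k_i)-E_0+1-\lambda&\text{if it is covered by $I_i$ alone},\\
H(k_i+k_{i+1})-E_0+2-\lambda&\text{if it is the overlap of $I_i$ and $I_{i+1}$}.
\end{cases}
\]
The integrands are nonnegative, so we may integrate over the lengths first. This replaces each $e^{-\ell L}$ by $L^{-1}$. In the first and third cases $L^{-1}$ is at most $G(0)$ and $G(k_i+k_{i+1})$, respectively. In the second case $L\ge a(k_i)$, and hence
\[
L^{-1}\le\Big(1+\frac{\lambda}{a(k_i)}\Big)(L+\lambda)^{-1}\le h(k_i)\,G(k_i).
\]
By (\ref{concave}), $h$ is bounded on each set $D=\{1/j\le|k|\le j\}$. We apply Proposition 3 on $D$ and let $j\to\infty$ by monotone convergence. Each choice of junction types then contributes at most $4^{-n}$, and the empty chain contributes at most $1$. The total is at most $1+\sum_{n\ge1}2^{n-1}4^{-n}=3/2$, which proves (\ref{lap1}).

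For (\ref{lap2}), we bound $1-e^{-\varepsilon T}$ by the sum of $1-e^{-\varepsilon\ell}$ over the segments. In each resulting term, one factor $L^{-1}$ is replaced by $\varepsilon L^{-1}(L+\varepsilon)^{-1}$. On the $n+1$ segments of the first and third kinds this operator is at most $\varepsilon L^{-1}$. On the $n$ segments of the second kind it is at most $h_\varepsilon(k_i)G(k_i)$. Proposition 3 now gives the bound
\[
\varepsilon+\sum_{n\ge1}2^{n-1}\Big[(n+1)\,\varepsilon\,4^{-n}+n\,B(h_\varepsilon)\,4^{-(n-1)}\Big]=\frac52\,\varepsilon+4B(h_\varepsilon).
\]

Finally, (\ref{lap1}) implies that $\mu_P$ gives no mass to $(-\infty,E_0+\lambda]$, and (\ref{pf}) yields $E(P)\ge E_0+\lambda$. \hfill$\square$

\medskip
At $\lambda=1$ the function $h$ is singular at the origin. We control the singularity by applying Proposition 4 twice, first with $\lambda=1/2$.

\medskip
\noindent PROPOSITION 5. (Reaching the threshold) \emph{There is $P_1\le C(1+\alpha)^7$ such that
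\begin{equation}\label{half}
E(k)\ge E_0+\tfrac12\qquad\text{for }|k|\ge P_1.
\end{equation}
Given any $P_1>0$ that satisfies (\ref{half}), set
\begin{equation}\label{choice}
K=\max\Big\{336(1+\alpha)b,\;\big(17(1+\alpha)P_1^3\big)^{1/2}\Big\},\qquad P_*=5(1+\alpha)K^2.
\end{equation}
Then, for all $|P|\ge P_*$ and $T>0$, we have $E(P)=E_*$ and $e^{E_*T}Z_T(P)\le19\,T^{-3/2}$.}

\medskip
{\bf Proof:} For $\lambda=1/2$ we have $a\ge1/2$ and $h\le3$. By (\ref{B}), $B(h)\le42\alpha b/K$, which is at most $1/4$ when $K=168(1+\alpha)b$. Proposition 4 gives (\ref{half}) with $P_1=5\cdot168^2(1+\alpha)^3b^2$.

Now take $\lambda=1$, and take $K$ as in (\ref{choice}). By (\ref{half}), concavity (\ref{concave}) and (K2),
\[
\tfrac12\min\{1,|k|^2/P_1^2\}\le a(k)=E(k)-E_0\le1.
\]
Thus $h(k)\le3+2P_1^2|k|^{-2}\one_{\{|k|<P_1\}}$. The second term has integral $8\pi P_1^3$, so (\ref{B}) gives
\[
B(h)\le\frac{42\alpha b}K+\frac{4\sqrt e}{\pi}\,\frac{\alpha P_1^3}{K^2}\le\frac18+\frac18.
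\]
Proposition 4 yields $E(P)\ge E_*$ for $|P|\ge P_*$, and equality follows from (K2).

For the decay, let $0<\varepsilon\le1$. On $\{|k|\ge P_1\}$ we have $h_\varepsilon\le6\varepsilon$. On $\{|k|<P_1\}$ we have
\[
h_\varepsilon\le\frac{2\varepsilon}{a_0(a_0+\varepsilon)},\qquad a_0=\frac{|k|^2}{2P_1^2},
\]
and this majorant has integral $8\sqrt2\,\pi^2P_1^3\sqrt\varepsilon$ over $\R^3$. By (\ref{B}),
\[
B(h_\varepsilon)\le\frac{84\alpha b}K\,\varepsilon+4\sqrt{2e}\,\frac{\alpha P_1^3}{K^2}\sqrt\varepsilon\le\sqrt\varepsilon.
\]
Let $\tilde\mu$ be the law of $x-E_*$ when $x$ has law $\mu_P$. It is carried by $(0,\infty)$, and (\ref{lap2}) reads
\[
\int\frac{\varepsilon}{x(x+\varepsilon)}\,\tilde\mu(dx)\le7\sq\!\!\phantom{}\sqrt\varepsilon .
\]
The integrand is at least $1/(2\varepsilon)$ on $(0,\varepsilon]$, so $\tilde\mu((0,\varepsilon])\le14\varepsilon^{3/2}$. This bound is trivial for $\varepsilon>1$. Consequently
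\[
e^{E_*T}Z_T(P)=T\int_0^\infty e^{-\varepsilon T}\tilde\mu((0,\varepsilon])\,d\varepsilon\le\frac{21\sqrt\pi}{2}\,T^{-3/2}\le19\,T^{-3/2}.
\]
\hfill$\square$

\medskip
The decisive use of the dimension is the integrability of $|k|^{-2}$ near the origin. It fails in one and two dimensions, in agreement with Spohn (1988).

\section{Application to the Energy--Momentum Relation}

It remains to exclude a ground state whenever $E(P)=E_*$, including at $|P|=P_c$, and to prove the lower bound in (d). Both follow from the terms of (\ref{dyson}) that contain one long interval. Results on the absence of a ground state at the threshold, conditional on the threshold being reached, are given by M{\o}ller (2006) and Polzer (2023). We prove a quantitative version. By (K2) and (\ref{pf}), $z(0)>0$.

\medskip
\noindent PROPOSITION 6. (Contribution of one long phonon) \emph{Let $P\in\R^3$, $\delta=E_*-E(P)$ and $\kappa=\alpha z(0)/(8(1+|P|)^2)$. Then $z(P)\le26\sqrt\delta/\kappa$, and for $T\ge2$
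\[
e^{E_*T}Z_T(P)\ge\kappa\,e^{-|P|^2-2|E_*|}(1+T)^{-3/2}.
\]}

{\bf Proof:} In (\ref{dyson}) with $f\equiv P$, an interval of length $\ell$ together with all configurations inside it has weight
\[
Q_\ell=e^{-\ell}\int v(P-q)^2Z_\ell(q)\,dq.
\]
By (\ref{free}), $Z_\ell(q)\ge z(0)e^{-E_0\ell-|q|^2\ell/2}$. Restricting the integral to $|q|\le(1+\ell)^{-1/2}$ gives
\begin{equation}\label{arch}
Q_\ell\ge\frac{4\pi}{3\sqrt e}\cdot\frac{\alpha z(0)}{2\pi^2(1+|P|)^2}\cdot\frac{e^{-E_*\ell}}{(1+\ell)^{3/2}}\ge\kappa\,\frac{e^{-E_*\ell}}{(1+\ell)^{3/2}}.
\end{equation}
Keeping only the terms in which one interval $[s,t]$, with $s<1$ and $t>T-1$, contains all the others, we find
\[
Z_T(P)\ge\int_0^1\int_{T-1}^Te^{-|P|^2(s+T-t)/2}\,Q_{t-s}\,dt\,ds.
\]
With (\ref{arch}) this proves the second assertion.

For the first, call an interval $[s,t]$ \emph{isolated} in a term of (\ref{dyson}) if every other interval lies in one of $(0,s)$, $(s,t)$ and $(t,T)$. Distinct isolated intervals are disjoint, so their lengths sum to at most $T$. Once an isolated interval is specified, the sums over the three regions factorize. Hence
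\[
TZ_T(P)\ge\iint_{0<s<t<T}(t-s)\,Z_s(P)\,Q_{t-s}\,Z_{T-t}(P)\,ds\,dt.
\]
The function $e^{E(P)s}Z_s(P)$ decreases to $z(P)$ as $s\to\infty$. Multiplying by $e^{E(P)T}/T$, letting $T\to\infty$ and using (\ref{arch}), we obtain
\[
z(P)\ge z(P)^2\,\kappa\int_0^\infty\ell(1+\ell)^{-3/2}e^{-\delta\ell}\,d\ell.
\]
If $\delta=0$ the integral diverges, so $z(P)=0$. Otherwise $0<\delta\le1$, and the range $1\le\ell\le2/\delta$ contributes at least $2^{-1/2}e^{-2}(\sqrt2-1)\,\delta^{-1/2}\ge\delta^{-1/2}/26$. \hfill$\square$

\medskip
{\bf Proof of the Theorem:} Define $P_c=\inf\{|P|:E(P)=E_*\}$. Proposition 5 gives $P_c\le P_*\le C(1+\alpha)^{23}$, and (\ref{free}) gives $P_c\ge\sqrt2$. By (\ref{concave}), $E$ is nondecreasing in $|P|$ and continuous for $P\neq0$. With (K2), this shows that $E(P)=E_*$ exactly when $|P|\ge P_c$. For $|P|<P_c$, (K2) provides an isolated eigenvalue. For $|P|\ge P_c$, Proposition 6 gives $z(P)=0$, so there is no ground state by (\ref{pf}). This proves (a). Part (c) follows from Proposition 6, because $\kappa$ is bounded below on $\{|P|\le P_c\}$. The two inequalities in (d) are contained in Propositions 5 and 6.

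It remains to obtain the stated exponents. By (K3) there is $\alpha_0\ge1$ such that, for $\alpha\ge\alpha_0$, condition (\ref{half}) holds with $P_1=2\sqrt m\,\alpha^2$, while $E(P)<E_*$ at $|P|=\sqrt m\,\alpha^2$. With this $P_1$, (\ref{choice}) gives $K^2\le C\alpha^7$, and therefore
\[
\sqrt m\,\alpha^2\le P_c\le P_*\le C\alpha^8.
\]
For $\alpha<\alpha_0$, both $P_c$ and $P_*$ lie between $\sqrt2$ and a universal constant. This proves (b) and the bound on $P_*$ in (d). \hfill$\square$

\section{Conclusion}

We have shown that the energy--momentum relation of the three-dimensional Fr\"ohlich polaron meets the continuous spectrum at a finite momentum for every coupling constant, and that the ground state disappears exactly there. The argument needs no smallness of $\alpha$. Its small parameter is the weight of an interval in a chain, and the scale mixture allows us to separate these intervals from the rest of the phonon cloud without approximating the cloud.

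Several finer questions are not settled here. The limit (K3) suggests that $P_c$ has order $\alpha^2$ at strong coupling, whereas our upper bound has order $\alpha^8$. We prove the $T^{-3/2}$ upper bound for $|P|\ge P_*$, and expect it for all $|P|>P_c$. The rate at which $E(P)$ approaches $E_*$ as $|P|\uparrow P_c$ is also left open.

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Betz, V. and Polzer, S. (2023). Effective mass of the polaron: a lower bound. \emph{Comm. Math. Phys.}, 399.

Brooks, M. and Seiringer, R. (2024). The Fr\"ohlich polaron at strong coupling: Part II, energy-momentum relation and effective mass. \emph{Publ. Math. IH\'ES}, 140.

Brydges, D. and Spencer, T. (1985). Self-avoiding walk in 5 or more dimensions. \emph{Comm. Math. Phys.}, 97, 125--148.

Dahlb{\ae}k, J. (2017). \emph{Spectral Analysis of Large Particle Systems}. PhD thesis, Aarhus University.

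Fr\"ohlich, H. (1954). Electrons in lattice fields. \emph{Adv. Phys.}, 3, 325--361.

Greenlaw, K., Szefer, E., Graham, J., Lesperance, M. and Nathoo, F.S. (2016). A Bayesian group sparse multi-task regression model for imaging genetics. arXiv:1605.02234.

Griesemer, M. and W\"unsch, A. (2016). Self-adjointness and domain of the Fr\"ohlich Hamiltonian. \emph{J. Math. Phys.}, 57, 021902.

Kyung, M., Gill, J., Ghosh, M. and Casella, G. (2010). Penalized regression, standard errors, and Bayesian lassos. \emph{Bayesian Anal.}, 5, 369--411.

Last, G. and Penrose, M. (2018). \emph{Lectures on the Poisson Process}. Cambridge University Press.

Levinson, Y.B. and Rashba, E.I. (1973). Electron-phonon and exciton-phonon bound states. \emph{Rep. Prog. Phys.}, 36, 1499--1565.

Lieb, E.H. and Yamazaki, K. (1958). Ground-state energy and effective mass of the polaron. \emph{Phys. Rev.}, 111, 728--733.

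Mitrouskas, D., My\'sliwy, K. and Seiringer, R. (2023). Optimal parabolic upper bound for the energy-momentum relation of a strongly coupled polaron. \emph{Forum Math. Sigma}, 11.

Miyao, T. (2010). Nondegeneracy of ground states in nonrelativistic quantum field theory. \emph{J. Operator Theory}, 64, 207--241.

M{\o}ller, J.S. (2006). The polaron revisited. \emph{Rev. Math. Phys.}, 18, 485--517.

Mukherjee, C. and Varadhan, S.R.S. (2020). Identification of the polaron measure I: fixed coupling regime and the central limit theorem for large times. \emph{Comm. Pure Appl. Math.}, 73, 350--383.

Park, T. and Casella, G. (2008). The Bayesian lasso. \emph{J. Amer. Statist. Assoc.}, 103, 681--686.

Polzer, S. (2023). Renewal approach for the energy-momentum relation of the Fr\"ohlich polaron. \emph{Lett. Math. Phys.}, 113.

Prokof'ev, N.V. and Svistunov, B.V. (1998). Polaron problem by diagrammatic quantum Monte Carlo. \emph{Phys. Rev. Lett.}, 81, 2514--2517.

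Sellke, M. (2024). Almost quartic lower bound for the Fr\"ohlich polaron's effective mass via Gaussian domination. \emph{Duke Math. J.}, 173.

Spohn, H. (1988). The polaron at large total momentum. \emph{J. Phys. A}, 21, 1199--1211.

Whitfield, G. and Puff, R. (1965). Weak-coupling theory of the polaron energy-momentum relation. \emph{Phys. Rev.}, 139, A338--A342.

\endgroup

\pagebreak
\begin{center}
\textbf{\Large Supplemental Materials}
\end{center}
\setcounter{section}{0}
\renewcommand{\thesection}{S\arabic{section}}

\section{Derivations for the Semigroup and the Resolvent}

\noindent{\bf The expansion (\ref{dyson}).}
Let $v_\Lambda=v\one_{\{|k|\le\Lambda\}}$. Write the cutoff Hamiltonian as $H^0(q)-\Phi_\Lambda$, where $H^0(q)=\frac12|q-P_f|^2+N$. The operator $H^0(q)$ is nonnegative and commutes with $N$, and
\[
\|\Phi_\Lambda\psi\|\le2\|v_\Lambda\|_2\,\|(N+1)^{1/2}\psi\|.
\]
Expand the product of semigroups in powers of $\Phi_\Lambda$ by Duhamel's formula. The term of order $j$, applied to $\Omega$, has norm at most $(2T\|v_\Lambda\|_2)^j/\sqrt{j!}$, so the series converges. It converges in the same way on every vector with a bounded number of phonons.

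In the vacuum expectation, the commutation relations pair the creation of a phonon of momentum $k_i$ at time $s_i$ with its annihilation at a later time $t_i$. Each pair has weight $v_\Lambda(k_i)^2$. At time $\tau$ the operator $H^0(f(\tau))$ acts as multiplication by
\[
\frac12\Big|f(\tau)-\sum_ik_i\one_{I_i}(\tau)\Big|^2+\sum_i\one_{I_i}(\tau).
\]
This gives (\ref{dyson}) with $v_\Lambda$ in place of $v$, where $1/n!$ accounts for the labelling of the pairs. As $\Lambda\to\infty$, the semigroups converge by (K1) and the series converges monotonically.

\medskip
\noindent{\bf The spectral statements (\ref{pf}).}
Regard a vector in $\mathcal F$ as a sequence of functions of the phonon momenta, and write $H=H(P)$. Every Duhamel term preserves nonnegativity, and hence so does $e^{-TH}$. The $n$-phonon component of $\chi=e^{-H}\Omega$ is bounded below by the term with $n$ creations and no annihilation. Thus $\chi$ is strictly positive almost everywhere.

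It follows that the vectors $\psi$ satisfying $|\psi|\le r\chi$ for some $r>0$ are dense. For each of them,
\[
\ip{\psi}{e^{-TH}\psi}\le r^2\ip{\chi}{e^{-TH}\chi}=r^2Z_{T+2}(P).
\]
Their spectral measures therefore vanish below $\inf\operatorname{supp}\mu_P$, which proves the first statement.

If $\psi$ is a ground state, then $\ip{|\psi|}{e^{-H}|\psi|}\ge\ip{\psi}{e^{-H}\psi}$, so $|\psi|$ is also a ground state. Hence $e^{-E(P)}\ip{|\psi|}{\Omega}=\ip{|\psi|}{\chi}>0$, and $z(P)>0$. The converse is immediate.

\medskip
\noindent{\bf The resolvent bound (\ref{resolvent}).}
The form $H(q)-\frac14|q-P_f|^2$ is (\ref{ham}) with its kinetic term halved. The unitary dilation associated with $k=\sqrt2\,k'$ transforms it into (\ref{ham}) at momentum $q/\sqrt2$ and coupling $\sqrt2\,\alpha$. By (K1) it is therefore bounded below by $-b$, for some $b$ that does not depend on $q$ and satisfies $1\le b\le C(1+\alpha)^2$. Testing $H(0)$ on $\Omega$ gives $E_0\le0$. With (\ref{concave}), we thus have the two form inequalities
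\[
H(q)-E_0+1\ge1,\qquad H(q)-E_0+1\ge\tfrac14|q-P_f|^2-b+1.
\]
Averaging them with weights $1-1/(2b)$ and $1/(2b)$ yields
\[
H(q)-E_0+1\ge\frac12+\frac{|q-P_f|^2}{8b},
\]
and inversion reverses the order of positive operators.

Finally, $H(q)-H(q')=\frac12(|q|^2-|q'|^2)-(q-q')\cdot P_f$ as forms. The last display shows that $P_f$ is form bounded relative to $H(q)$. Hence $q\mapsto H(q)$ is continuous in the norm resolvent sense, which supplies the measurability needed to apply Proposition 3.

\end{document}
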